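\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\A}{\mathbf{A}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
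\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\re}{Re}

\title[Low-lying zeros in a wider range]{Low-lying zeros for quaternion algebras\\ in a wider range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-level density of the universal family of a totally definite quaternion algebra, ordered by analytic conductor and counted without weights. Lesesvre verified the Katz--Sarnak prediction for Fourier support in $(-2/3,2/3)$. Over every totally real field, we extend this to $(-2,2)$ unconditionally and to $(-4,4)$ under the generalized Riemann hypothesis. The first result comes from an optimal mean square bound for traces of Hecke operators on the family. The second implies that at least a quarter of the central values are nonzero.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

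Let $F$ be a totally real field of degree $d$, with adele ring $\A$. Let $B$ be a totally definite quaternion algebra over $F$, ramified at the set of places $R$, and let $G$ be the quotient of $B^\times$ by its center. The universal family $\cA(G)$ consists of the infinite-dimensional automorphic representations of $G(\A)$. They correspond to the Hilbert newforms with trivial central character, of all even weights and all levels, that are square-integrable at the finite places of $R$. With $c(\pi)$ the analytic conductor, put
\[
\cA(Q)=\{\pi\in\cA(G): c(\pi)\leqslant Q\}.
\]
By the counting law of Lesesvre \cite{L1}, $|\cA(Q)|/Q^2$ has a positive limit.

Throughout, $\phi$ is an even Schwartz function whose Fourier transform $\widehat\phi(y)=\int\phi(x)e^{-2\pi ixy}dx$ has compact support. Writing $\frac12+i\gamma_\pi$ for the nontrivial zeros of $L(s,\pi)$, set
\[
D(\pi,\phi)=\sum_{\gamma_\pi}\phi\Big(\gamma_\pi\frac{\log c(\pi)}{2\pi}\Big).
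\]
The density conjecture \cite{KS} predicts that the average of $D(\pi,\phi)$ tends to $\int\phi W_O$, where $W_O=1+\frac12\delta_0$. The main theorem of \cite{L2} proves this when $\widehat\phi$ is supported in $(-2/3,2/3)$. We triple that range.

\begin{thm}\label{thm:A}
If $\widehat\phi$ is supported in $(-2,2)$, then, as $Q\to\infty$,
\[
\frac1{|\cA(Q)|}\sum_{\pi\in\cA(Q)}D(\pi,\phi)=\widehat\phi(0)+\frac12\phi(0)+O\Big(\frac1{\log Q}\Big).
\]
\end{thm}

Since the support exceeds $[-1,1]$, this separates the type of symmetry $\mathrm O$ from $\mathrm{SO(even)}$ and $\mathrm{SO(odd)}$, a point left open in \cite{L2}.

By GRH we mean the Riemann hypothesis for the Hecke $L$-functions of $F$, and for $L(s,\pi)$ and $L(s,\Ad\pi)$ for all cuspidal $\pi$ on $\PGL_2(\A)$.

\begin{thm}\label{thm:B}
Assume GRH. If $\widehat\phi$ is supported in $(-4,4)$, then
\[
\lim_{Q\to\infty}\frac1{|\cA(Q)|}\sum_{\pi\in\cA(Q)}D(\pi,\phi)=\widehat\phi(0)+\frac12\phi(0).
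\]
\end{thm}

Theorem \ref{thm:A} rests on square-root cancellation over the whole family. Let $\lambda_\pi(\p^\nu)$ be the unitarily normalized Hecke eigenvalue if $\pi$ is unramified at $\p$, and $0$ otherwise. Call a function $\beta$ on $\cA(G)$ \emph{admissible} if $|\beta|\leqslant1$ and $\beta(\pi)$ depends only on the weight and the conductor ideal of $\pi$.

\begin{thm}\label{thm:C}
There is a finite set of places $S$ such that, for all $X,Q\geqslant1$, all admissible $\beta$ and all $\eps>0$,
\[
\sum_{\substack{\p\notin S\\ N\p\leqslant X}}\Big|\sum_{\pi\in\cA(Q)}\beta(\pi)\lambda_\pi(\p)\Big|^2\ll_{F,B,\eps} XQ^2(XQ)^\eps.
\]
\end{thm}

This is optimal up to $(XQ)^\eps$. Indeed, for $\beta=1$, fixed $Q$ and $X\to\infty$, Rankin--Selberg theory shows that the left side is asymptotic to $|\cA(Q)|X/\log X$.

Let $p_m(Q)$ be the proportion of $\pi\in\cA(Q)$ for which $L(s,\pi)$ vanishes to order exactly $m$ at $1/2$.

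\begin{coro}\label{coro}
Under GRH,
\[
\limsup_{Q\to\infty}\sum_{m\geqslant1}mp_m(Q)\leqslant\frac34\qquad\text{and}\qquad\liminf_{Q\to\infty}p_0(Q)\geqslant\frac14.
\]
\end{coro}

The bound for the average order in \cite{L2} is $2$, which gives no information on $p_0(Q)$.

\subsection{Earlier work}

Most results going beyond $(-1,1)$ for $\mathrm{GL}_2$ use the Petersson or Kuznetsov formula, which counts forms with harmonic weights. To remove these weights one assumes the Riemann hypothesis for $L(s,\pi)$ and $L(s,\Ad\pi)$. Under GRH, Iwaniec, Luo and Sarnak \cite{ILS} reached $(-2,2)$ over $\mathbf Q$. For Hilbert forms of squarefree level, Liu and Miller \cite{LM} and Hamieh and Wong \cite{HW} reached $(-3/2,3/2)$, again under GRH.

Over $\mathbf Q$ there are unconditional results with harmonic weights. The range $(-2,2)$ is known for level one on average over the weight \cite{ILS}, and for Maass forms of prime level \cite{CDFMS}. A slightly shorter range is obtained in \cite{DFS} for holomorphic forms of prime level. Theorem \ref{thm:A} needs neither weights nor hypotheses, and appears to be new even over $\mathbf Q$. It does not use the recent announcement on the Riemann hypothesis for Dirichlet $L$-functions reported in \cite{CDFMS}.

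The closest work to Theorem \ref{thm:B} is that of Baluyot, Chandee and Li \cite{BCL}. Under GRH they obtain $(-4,4)$ over $\mathbf Q$, for a fixed weight $k>2$, with harmonic weights and a smooth average over the level; see \cite{CLM} for the even and odd subfamilies. Two ideas in our proof of Theorem \ref{thm:B} are theirs: the passage to the complementary level, and the use of the spectral integral to control the Eisenstein series with trivial character. What is added here is the treatment of all totally real fields, of all weights including two, and of the unweighted family with its sharp cutoff. The conjecture for arbitrary support remains open.

\subsection{Organization of this article}

Section \ref{sec:ground} collects standard tools. In Section \ref{sec:trace} we write the Selberg trace formula as a sum of singular series in $t^2-4n$. As in \cite{FLN,Al}, the one-dimensional representations cancel the zero frequency in $t$. Section \ref{sec:local} controls the local weights uniformly in the conductor. Section \ref{sec:mean} proves Theorem \ref{thm:C}. There, small moduli are handled by the additive large sieve, and large moduli by combining Hua's fourth moment of the theta sum with Heath-Brown's quadratic large sieve. Theorem \ref{thm:A} follows in Section \ref{sec:low}. Section \ref{sec:grh} proves Theorem \ref{thm:B}, and Section \ref{sec:nv} the corollary.

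\section{Groundwork}\label{sec:ground}

Implied constants may depend on $F$, $B$, $\phi$ and $\eps$. At a finite place $v$ we write $\cO_v$, $\p_v$, $q_v$ for the integers, the maximal ideal and its norm, and $K_0(\p_v^e)\subset\PGL_2(\cO_v)$ for the usual congruence subgroup. Haar measures give volume one to $G_v$ for $v\in R$, and to $\PGL_2(\cO_v)$ for finite $v$. We put $\lambda_2=\mu\star\mu$.

\subsection{Decomposition of the universal family}

Fix a finite set of places $S\supset R$, containing those that divide $2$ or the different, such that the ring $\fo$ of $S$-integers is principal. Up to the end of Section \ref{sec:low}, ideals are ideals of $\fo$.

The \emph{type} $\tau$ of $\pi$ consists of its weights $k_v=\dim\pi_v+1$ at the real places and its conductor exponents $e_v$ at the finite places of $S$. Let $\cA(\tau,\q)$ be the set of $\pi$ of type $\tau$ whose conductor outside $S$ is $\q$. On this set $c(\pi)=c(\tau)N\q$, and $c(\pi)\geqslant2$. Put
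\[
H_v=k_v\quad(v\mid\infty),\qquad H_v=q_v^{e_v}\quad(v\in S\text{ finite}),\qquad H=H(\tau)=\prod_{v\in S}H_v.
\]
Since $c(\tau)\asymp H(\tau)\prod_{v\mid\infty}k_v$, we have
\begin{equation}\label{eq:types}
\sum_{c(\tau)\leqslant Q}\frac{H(\tau)}{c(\tau)}\ll Q^\eps,\qquad\sum_\tau\frac{H(\tau)}{c(\tau)^2}<\infty.
\end{equation}

\subsection{Zeros and Hecke eigenvalues}

For $\nu=1,2$ let
\[
P^{(\nu)}(\pi,\phi)=\frac2{\log c(\pi)}\sum_{\p\notin S}\lambda_\pi(\p^\nu)\frac{\log N\p}{N\p^{\nu/2}}\,\widehat\phi\Big(\frac{\nu\log N\p}{\log c(\pi)}\Big).
\]

\begin{lemma}\label{lem:explicit}
For $\pi\in\cA(\tau,\q)$,
\[
D(\pi,\phi)=\widehat\phi(0)+\frac{\phi(0)}2-P^{(1)}(\pi,\phi)-P^{(2)}(\pi,\phi)+O\Big(\frac1{\log c(\pi)}\Big(1+\sum_{\p\mid\q}\frac{\log N\p}{N\p}\Big)\Big).
\]
\end{lemma}

\begin{proof}
Apply the explicit formula \cite[Theorem 5.12]{IK}, as in \cite[Section 2]{L2}. The conductor and the gamma factors give $\widehat\phi(0)+O(1/\log c(\pi))$. At an unramified prime the Satake parameters have modulus one \cite{Bl}, and the sum of their squares is $\lambda_\pi(\p^2)-1$. The term $-1$ gives $\phi(0)/2$ by the prime ideal theorem. At a ramified prime the parameters have modulus at most $N\p^{-1/2}$, because the central character is trivial. So the ramified primes, the primes of $S$ and the powers $\nu\geqslant3$ all fall in the error term.
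\end{proof}

\subsection{Sums over $S$-integers}

Let $\psi$ be the standard character of $\A/F$. Additive groups carry self-dual measures. On $F_S=\prod_{v\in S}F_v$ put $|x|=\prod_v|x|_v$ and $e(x)=\prod_v\psi_v(x_v)$. Then $\fo$ is a self-dual lattice in $F_S$, and $|x|=N(x\fo)$ for nonzero $x\in\fo$. A \emph{box} is a product of balls, one in each $F_v$. We write $\den\xi$ for the denominator ideal of $\xi\in F$. We use four facts.

\smallskip
(L1) If distinct points of a set satisfy $|x-x'|\geqslant\delta$, then a box of volume $V$ contains $O(1+V/\delta)$ of them, as one sees by cutting it into smaller boxes. This applies to $\fo$ with $\delta=1$, and to $\{\xi:N\den\xi\leqslant C\}$ with $\delta=C^{-2}$.

\smallskip
(L2) By the unit theorem, a nonzero ideal has $O(Y^\eps)$ generators $x$ with $\max_v|x|_v\leqslant Y$. Hence, for $h\neq0$, the equation $t^2-t'^2=h$ has $O(Y^\eps)$ solutions in $\fo$ with all $|t|_v,|t'|_v\leqslant Y$.

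\smallskip
(L3) For a box $J$ of volume $V$, and $\xi\in F/\fo$ restricted by $N\den\xi\leqslant C$,
\[
\sum_{n\in J\cap\fo}\Big|\sum_\xi z_\xi e(n\xi)\Big|^2\ll(V+C^2)\sum_\xi|z_\xi|^2.
\]
To see this, majorize $\mathbf 1_J$ by a function whose Fourier transform is $O(V)$ and is supported in a box of volume $O(1/V)$. Then use Poisson summation and (L1).

\smallskip
(L4) Let $\Delta_0$ run over the squarefree elements of $\fo$ modulo $\fo^{\times2}$, and $\fr$ over squarefree ideals. Then
\[
\sum_{|\Delta_0|\leqslant K}\Big|\sum_{N\fr\leqslant C}z_\fr\Big(\frac{\Delta_0}\fr\Big)\Big|^2\ll(KC)^\eps(K+C)\sum_\fr|z_\fr|^2.
\]
This is the quadratic large sieve of Heath-Brown \cite{HB}, extended to number fields by Goldmakher and Louvel. Precisely, it is the dual form of \cite[Theorem 1.1]{GL} for the characters of \cite[Section 2]{GL}. These differ from $(\Delta_0/\cdot)$ by one of the finitely many symbols $(u/\cdot)$ with $u\in\fo^\times/\fo^{\times2}$.

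\section{Trace formula}\label{sec:trace}

\subsection{The test function}

Fix $\tau$, $\q$ and $\n=\p^\nu$, with $\nu\in\{0,1,2\}$ and $\p\nmid\q$. Define $f=\prod_vf_v$ as follows.
\begin{itemize}
\item For $v\in R$, $f_v$ is the sum of the characters of the irreducible representations of $G_v$ with the weight or conductor prescribed by $\tau$.
\item For $v\notin R$, $v\neq\p$, with prescribed conductor exponent $e$, we take $f_v=\epsilon_e-2\epsilon_{e-1}+\epsilon_{e-2}$. Here $\epsilon_e$ is the idempotent of $K_0(\p_v^e)$, and $\epsilon_e=0$ for $e<0$.
\item $f_\p$ is $N\n^{-1/2}$ times the indicator of the classes of integral matrices whose determinant has valuation $\nu$.
\end{itemize}
By orthogonality of characters and newform theory \cite{Ca}, the trace of $f$ on $\pi\in\cA(G)$ is $\lambda_\pi(\n)$ if $\pi\in\cA(\tau,\q)$, and $0$ otherwise.

Let $X\leqslant N\n<2X$. Let $s_X\in F_S$ equal $X^{1/2d}$ at the real places and $1$ elsewhere, so that $|s_X|=\sqrt X$. Let $n$ run over representatives for the $2^{|S|}$ classes of generators of $\n$ modulo $\fo^{\times2}$. By the unit theorem we may arrange that
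\begin{equation}\label{eq:n}
n=n_0s^2,\qquad s\in s_X\Omega,
\end{equation}
where $\Omega\subset F_S^\times$ is a fixed compact set and $n_0$ lies in a fixed set of representatives of $F_S^\times/F_S^{\times2}$. We take $n_0$ equal to $\pm1$ at real places, and of valuation $0$ or $1$ at finite places.

On adelic quaternions of reduced norm $n$ we have $f=N\n^{-1/2}\prod_v\Phi_v$. Here $\Phi_v$ is the pull-back of $f_v$ to $B_v^\times$ if $v\in S$. If $v\notin S$, it is obtained by replacing each $\epsilon_e$ with the indicator of the Eichler order of level $\p_v^e$ times the index of $K_0(\p_v^e)$; at $\p$ it is the indicator of $M_2(\cO_\p)$.

\subsection{Local densities}

Let $\delta_v(t,n)\,dt\,dn$ be the image of the measure $\Phi_v(\gamma)\,d\gamma$ under $(\tr,\Nrd):B_v\to F_v^2$. For $v\in S$ put $w_v(t)=\delta_v(t,n_0)$, and let $w=\prod_{v\in S}w_v$. By homogeneity,
\[
\prod_{v\in S}\delta_v(t,n)=|s|\,w(t/s).
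\]

At a finite split place, let $\rho_i(t,n)$ be the number of roots of $x^2-tx+n$ modulo $\p_v^i$. For integral $t,n$, the density attached to the Eichler order of level $\p_v^e$ is
\begin{equation}\label{eq:eichler}
(1-q_v^{-1})\sum_{i\geqslant e}q_v^{-i}\rho_i(t,n),
\end{equation}
up to a constant depending only on $v$, and equal to $1$ outside $S$. Indeed, for a matrix with entries $a,b,c,t-a$ we have $n=a(t-a)-bc$. If $v(c)=i$, then $bc$ is uniformly distributed in $\p_v^i$, and integration over $a$ and $b$ gives $\rho_i(t,n)$.

For $\xi\in F/\fo$ with denominator $\fr$, let $\mathcal G(\xi)=N\fr^{-1}\sum_{x\bmod\fr}e(\xi x^2)$. It has modulus $N\fr^{-1/2}$. For $\Delta\in\fo$ put
\[
g_\Delta(\fr)=\sum_{\den\xi=\fr}\mathcal G(\xi)e(-\xi\Delta).
\]
Then $\sum_{\fr\mid\fc}g_\Delta(\fr)$ is the number of square roots of $\Delta$ modulo $\fc$, so $g_\Delta$ is multiplicative. For $\Delta\neq0$, let $\m_\Delta^2$ be the largest square dividing $\Delta\fo$. Counting square roots modulo powers of a prime $\fl$ gives
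\begin{equation}\label{eq:g}
g_\Delta(\fl)=\Big(\frac\Delta\fl\Big),\qquad|g_\Delta(\fl^j)|\leqslant N\fl^{\min(j/2,\,v_\fl(\m_\Delta))},\qquad g_\Delta(\fl^j)=0\ \text{ for }j>v_\fl(\Delta)+1.
\end{equation}
The function $g_0$ is supported on squares. The mean of $g_{t^2-4n}(\fr)$ over $t\bmod\fr$ is a normalized Ramanujan sum:
\begin{equation}\label{eq:gbar}
\bar g_n(\fr)=\frac1{N\fr}\sum_{\den\xi=\fr}e(4n\xi),\qquad|\bar g_n(\fr)|\leqslant\frac{N(\fr,n)}{N\fr}.
\end{equation}

Let $\Delta=t^2-4n$. For $v\notin S$, the density \eqref{eq:eichler} equals $\sum_jq_v^{-\max(j,e)}g_\Delta(\p_v^j)$. So, when $\Delta$ is not a square,
\begin{equation}\label{eq:series}
\prod_{v\notin S}\delta_v(t,n)=\sum_\fr a_\q(\fr)g_\Delta(\fr),\qquad a_\q(\fr)=\sum_{\fd\mid\q}\lambda_2(\q/\fd)\prod_{\fl\mid\fd}\Big(1+\frac1{N\fl}\Big)\frac{N(\fd,\fr)}{N\fr}.
\end{equation}
Both sides are ordered by norm. Outside $\Delta\q$ the Euler factors are those of $L(1,(\Delta/\cdot))/\zeta_F(2)$. The standard power saving in sums of a nontrivial ray class character therefore gives, for some $\kappa=\kappa(F)>0$,
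\begin{equation}\label{eq:tail}
\sum_{N\fr>Y}a_\q(\fr)g_\Delta(\fr)\ll(|\Delta|N\q)^{O(1)}Y^{-\kappa}.
\end{equation}
We estimate the Euler factors with \eqref{eq:g} and \eqref{eq:gbar}, and use $L(1,(\Delta/\cdot))\ll|\Delta|^\eps$. This gives
\begin{equation}\label{eq:euler}
\sum_\fr a_\q(\fr)g_\Delta(\fr)\ll(|\Delta|N\q)^\eps N(\q,\m_\Delta),\qquad\sum_\fr|a_\q(\fr)\bar g_n(\fr)|\ll(|n|N\q)^\eps.
\end{equation}

\subsection{Elliptic terms and characters}

For every $\q$, even one divisible by $\p$, define
\[
E_n(\fr)=\sum_{t\in\fo}w(t/s)g_{t^2-4n}(\fr)-|s|\,\bar g_n(\fr)\int_{F_S}w,\qquad\cE_n(\q)=\sum_\fr a_\q(\fr)E_n(\fr).
\]
Only totally negative $t^2-4n$ occur, because $B$ is totally definite. Let $\mathcal V$ be the volume of $[G]=G(F)\backslash G(\A)$.

\begin{prop}\label{prop:trace}
If $\p\nmid\q$, then
\[
\sum_{\pi\in\cA(\tau,\q)}\lambda_\pi(\n)=\mathcal Vf(1)+\frac{\mathcal V}2\sum_n|n_0|^{-1/2}\cE_n(\q).
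\]
\end{prop}

\begin{proof}
By multiplicity one, the left side is $\int_{[G]}\sum_{\gamma\in G(F)}f(g^{-1}\gamma g)\,dg$ minus the contribution of the characters. Since $\fo$ is principal, a contributing $\gamma$ has a lift to $B^\times$ whose norm is one of the $n$. This lift is unique up to sign. The identity contributes $\mathcal Vf(1)$.

The map $\gamma\mapsto2\gamma-t$ identifies the noncentral elements of trace $t$ and norm $n$ with the pure quaternions of square $\Delta=t^2-4n\neq0$. The group $G$ is the special orthogonal group of this anisotropic ternary space. Siegel's mass formula, in the adelic form of \cite{We}, states that
\[
\int_{[G]}\ \sum_{\tr\gamma=t,\ \Nrd\gamma=n}\ \prod_v\Phi_v(g_v^{-1}\gamma g_v)\,dg=\mathcal V\prod_v\delta_v(t,n).
\]
With \eqref{eq:series} and $N\n^{-1/2}|s|=|n_0|^{-1/2}$, this gives the first term of $E_n(\fr)$.

The characters span the functions invariant under the norm one group $B^1(\A)$. Their contribution is thus obtained by averaging the kernel, in one variable, over $B^1(F)\backslash B^1(\A)$. This quotient has Tamagawa volume one, and the integral of $\Phi_v$ over $\{\Nrd=n\}$ for the corresponding local measure is $\int\delta_v(t,n)\,dt$. Unfolding gives
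\[
\frac{\mathcal V}2N\n^{-1/2}\sum_n\prod_v\int_{F_v}\delta_v(t,n)\,dt.
\]
Here an $n$ that is not a global reduced norm is negative at some real place, and contributes zero. The product over $v$ equals $|s|^2\int w\cdot\sum_\fr a_\q(\fr)\bar g_n(\fr)$, which gives the second term of $E_n(\fr)$.
\end{proof}

\section{Local weights}\label{sec:local}

We decompose $w$ into pieces living at a single scale, with control of the dependence on $\tau$. At real places put $q_v=2$.

\begin{lemma}\label{lem:local}
For $v\in S$ we can write $w_v=\sum_{j\geqslant0}w_{v,j}$ with the following properties, where $\eta=q_v^{-j}$. The $w_{v,j}$ are supported in a compact set independent of $\tau$ and $j$, and $\int w_{v,j}=0$ for $j\geqslant1$. They are smooth if $v$ is real, and constant on balls of radius $\eta$ if $v$ is finite. If $I$ runs over a partition of $F_v$ into balls of radius $\eta$, then
\begin{equation}\label{eq:cells}
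\sum_I\sup_I|\eta^iw_{v,j}^{(i)}|^2\ll_iH_v^2(1+j)\,\eta.
\end{equation}
Here $i\geqslant0$ is arbitrary at real places, and $i=0$ at finite places.
\end{lemma}

\begin{proof}
We drop the index $v$ and write $\Delta=t^2-4n_0$. In every case $w$ is supported on $|t|\ll1$. The set where $|\Delta|\leqslant y$ has measure $O(y)$.

\emph{Real places.} We have $w=0$ unless $n_0=1$. In that case $w(2\cos x)$ is a fixed multiple of $\sin((k-1)x)$ for $0\leqslant x\leqslant\pi$, and $w$ vanishes outside $[-2,2]$. Hence
\[
w(t+h)-w(t)\ll k\eta(\eta+|\Delta|)^{-1/2}\qquad(h\ll\eta).
\]
Let $\omega_\eta(t)=\eta^{-1}\omega(t/\eta)$, where $\omega$ is a fixed bump function of integral one. Take $w_0=w*\omega_1$ and $w_j=w*(\omega_\eta-\omega_{2\eta})$. For $j\geqslant1$ the displayed bound also holds for $\eta^iw_j^{(i)}(t)$. Summing its square over the $I$ gives \eqref{eq:cells}. The case $j=0$ is clear.

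At finite places, let $\mathrm E_j$ be the average over cosets of $\p^j$, and take $w_0=\mathrm E_0w$ and $w_j=\mathrm E_jw-\mathrm E_{j-1}w$. The formulas below show that $w$ is continuous, so it suffices to prove
\begin{equation}\label{eq:padic}
\|w\|_2\ll q^e,\qquad\|w-\mathrm E_jw\|_2^2\ll(1+j)q^{2e-2j}.
\end{equation}

\emph{Finite split places.} Here $w=0$ unless $n_0$ is a unit. By \eqref{eq:eichler}, $w$ is then a series $\sum_{i\geqslant0}z_i\rho_i(t,n_0)$ on $\cO_v$, with constants $z_i\ll q^{e-i}$. The function $\rho_i$ has period $\p^i$ and is $O(\min(q^{i/2},|\Delta|^{-1/2}))$. So $\|\rho_i\|_2^2\ll1+i$. Only the terms $i>j$ contribute to $w-\mathrm E_jw$, and \eqref{eq:padic} follows.

\emph{Finite ramified places.} Here $e\geqslant1$. Put $\|\gamma\|=|\Nrd\gamma|^{1/2}$ and $U=\{\gamma:\|\gamma-1\|\leqslant q^{-e/2}\}$. A representation of conductor exponent $e$ is trivial on $U$ \cite[Section 56]{BH}. We have $w(t)=f(\gamma_t)w^0(t)$, where $\gamma_t$ is any element of trace $t$ and norm $n_0$, and $w^0\geqslant0$ is the density of the constant function. By homogeneity on the pure quaternions, $w^0(t)/|\Delta|^{1/2}$ depends only on the square class of $\Delta$. It vanishes when $\Delta$ is a square.

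We claim that, for a small fixed $c>0$, both $w^0$ and the conjugacy class of $\gamma_t$ modulo $U$ are constant on the ball
\begin{equation}\label{eq:ball}
|t'-t|\leqslant c\min\big(|\Delta|,|\Delta|^{1/2}q^{-e/2}\big).
\end{equation}
Indeed $t'^2-4n_0=z^2\Delta$ with $|z-1|\ll|t'-t|/|\Delta|$. If $\gamma_t=(t+x)/2$, we may take $\gamma_{t'}=(t'+zx)/2$, and then $\|\gamma_{t'}-\gamma_t\|\ll cq^{-e/2}$.

For $m<e$, the set $|\Delta|=q^{-m}$ is covered by $O(q^{(e-m)/2})$ balls \eqref{eq:ball}. The elements with $|\Delta|\leqslant q^{-e}$ lie in $O(1)$ cosets of $F_v^\times U$. So the group $B_v^\times/F_v^\times U$, of order $O(q^{3e/2})$, has $O(q^{e/2})$ conjugacy classes. Thus $f$ is a sum of $O(q^{e/2})$ distinct irreducible characters. Cauchy--Schwarz and orthogonality give
\begin{equation}\label{eq:f1}
\|f\|_\infty=f(1)\ll q^e,\qquad\int|f(\gamma_t)|^2w^0(t)\,dt\ll\int_{G_v}|f|^2\ll q^{e/2}.
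\end{equation}
In particular $\|w\|_2\ll q^e$. By the claim, $w$ is constant on $t+\p^j$ unless $|\Delta|\ll y$, where $y=\max(q^{-j},q^{e-2j})$. Therefore
\[
\|w-\mathrm E_jw\|_2^2\leqslant\int_{|\Delta|\ll y}|w|^2\ll\min\big(y^{1/2}q^{e/2},\ y^2q^{2e}\big).
\]
If $j\leqslant e$, the first term is $q^{e-j}\leqslant q^{2e-2j}$. If $j\geqslant e$, the second is $q^{2e-2j}$.
\end{proof}

\begin{coro}\label{coro:trivial}
For $A\geqslant1$ and $X\leqslant N\n<2X$,
\begin{gather}
\sum_{N\q\leqslant A}|\cE_n(\q)|\ll HA\sqrt X(AX)^\eps,\label{eq:triv}\\
\sum_{N\q\leqslant A,\ \p\mid\q}|\cE_n(\q)|\ll HAX^{-1/2}(AX)^\eps\qquad\text{if }\n=\p.\label{eq:pq}
\end{gather}
Moreover $f(1)\ll HN\q/N\n^{1/2}$, with $f(1)=0$ if $\nu=1$, and
\begin{equation}\label{eq:count}
|\cA(\tau,\q)|\ll H(\tau)N\q.
\end{equation}
\end{coro}

\begin{proof}
Lemma \ref{lem:local} gives $\|w\|_\infty\ll H$, and $O(\sqrt X)$ values of $t$ contribute. Sum \eqref{eq:euler} over $\q$, using $\sum_{N\q\leqslant A}N(\q,\m)\ll AN\m^\eps$. This gives \eqref{eq:triv}. It also gives \eqref{eq:pq}, because $\p^2\nmid t^2-4n$ when $n$ generates $\p$. The bound on $f(1)$ follows from \eqref{eq:f1} and from $0\leqslant f_v(1)\leqslant q_v^e$ at split places other than $\p$. Finally \eqref{eq:count} follows from Proposition \ref{prop:trace} with $\nu=0$, where \eqref{eq:euler} gives $\cE_n(\q)\ll HN\q^\eps$.
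\end{proof}

\section{Mean square of traces}\label{sec:mean}

Let $X,C\geqslant1$ and $L=2XC$. In this section $A\preceq A'$ means $A\ll L^\eps A'$. Let $a(\fr)$ be supported on $C\leqslant N\fr<2C$, with $|a(\fr)|\leqslant1/C$. Put
\begin{equation}\label{eq:b}
b(\Delta)=\sum_\fr a(\fr)g_\Delta(\fr)=\sum_{\xi\in F/\fo}b_\xi e(-\xi\Delta).
\end{equation}
Here $|b_\xi|\leqslant C^{-3/2}$, and $b_\xi=0$ unless $N\den\xi<2C$.

\subsection{Convolution with the squares}

\begin{lemma}\label{lem:conv}
Let $\mathcal K\subset F_S$ be a fixed compact set. Let $(u_t)$ be supported on $\fo\cap s_X\mathcal K$, and let $J\subset s_X^2\mathcal K$ be a box of volume $V$. Then
\[
\mathcal M:=\sum_{n\in J\cap\fo}\Big|\sum_tu_tb(t^2-4n)\Big|^2\preceq
\begin{cases}(V+C^2)C^{-2}\sqrt X\,\|u\|_2^2&\text{if }C\leqslant\sqrt X,\\ X\|u\|_\infty^2&\text{if }C\geqslant\sqrt X.\end{cases}
\]
\end{lemma}

\begin{proof}
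Put $\theta(\alpha)=\sum_tu_te(\alpha t^2)$.

\emph{Small moduli.} By \eqref{eq:b}, (L3) and orthogonality,
\[
\mathcal M\ll\frac{V+C^2}{C^3}\sum_{N\fr<2C}\ \sum_{\xi\in\fr^{-1}/\fo}|\theta(\xi)|^2\ll\frac{V+C^2}{C^2}\sum_{t,t'}|u_t|^2\,\#\{\fr:N\fr<2C,\ \fr\mid t^2-t'^2\}.
\]
There are $O(C)$ moduli when $t'=\pm t$, and $\preceq1$ for each of the $O(\sqrt X)$ other $t'$. This proves the first bound.

\emph{Large moduli.} Choose a fixed $\chi\in C_c^\infty(F_S)$ equal to $1$ at all the points $(t^2-4n)/s_X^2$ that occur. Put $b_0(\Delta)=b(\Delta)\chi(\Delta/s_X^2)$ and $\widehat b_0(\alpha)=\sum_\Delta b_0(\Delta)e(-\alpha\Delta)$. By Parseval's identity on $F_S/\fo$,
\[
\mathcal M\leqslant\int|\theta|^2|\widehat b_0|^2.
\]
By Poisson summation, $\widehat b_0(\alpha)=X\sum_{\xi\in F}b_\xi\,\widehat\chi(s_X^2(\alpha+\xi))$. So (L1) gives
\begin{equation}\label{eq:sup}
\|\widehat b_0\|_\infty\ll XC^{-3/2}(1+C^2/X)\ll\sqrt C.
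\end{equation}

Next we claim that, for each ideal $\m$ with $N\m\ll\sqrt X$,
\begin{equation}\label{eq:fixedm}
\sum_{\m_\Delta=\m}|b_0(\Delta)|^2\preceq\frac X{CN\m^2}+1.
\end{equation}
Write $\Delta=\Delta_0m^2$, with $m$ a fixed generator of $\m$. By (L2), each class of $\Delta_0$ modulo $\fo^{\times2}$ occurs $\preceq1$ times. Write $\fr=\fr_1\fr_2$, with $\fr_1$ squarefree, $\fr_2$ squarefull and $(\fr_1,\fr_2)=1$. Then
\[
g_\Delta(\fr)=\mathbf 1_{(\fr_1,\m)=1}\Big(\frac{\Delta_0}{\fr_1}\Big)g_\Delta(\fr_2).
\]
For fixed $\fr_2$, (L4) shows that the sum over $\fr_1$ has squared $\ell^2$-norm in $\Delta_0$ at most $\preceq(X/N\m^2+C)/(CN\fr_2)$. By \eqref{eq:g},
\[
\sum_{N\fr_2<2C}\ \max_{\m_\Delta=\m}\frac{|g_\Delta(\fr_2)|}{N\fr_2^{1/2}}\leqslant\prod_{\fl\mid\m}(2v_\fl(\m)+2)\prod_{N\fl<2C}\Big(1+\frac1{N\fl}\Big)\preceq1.
\]
Minkowski's inequality now gives \eqref{eq:fixedm}.

Split $b_0=b_1+b_2$, where $b_1$ is the part with $\Delta\neq0$ and $N\m_\Delta^2\leqslant X/C$. There are $O(X/N\m^2)$ values of $\Delta$ with $\m_\Delta=\m$. Also $b(0)\ll1$, since $g_0$ is supported on squares. Summing \eqref{eq:fixedm} over $\m$, with Cauchy--Schwarz for the last bound, we get
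\[
\|b_1\|_2^2\preceq X/C,\qquad\|b_2\|_2^2\preceq\sqrt X,\qquad\|b_2\|_1\preceq\sqrt X.
\]
The Fourier coefficient of $|\theta|^2$ at $0$ is $O(\sqrt X\|u\|_\infty^2)$. By (L2), each of the $O(X)$ others is $\preceq\|u\|_\infty^2$. Hence
\[
\|\theta\|_4^2\preceq\sqrt X\|u\|_\infty^2,\qquad\int|\theta|^2|\widehat b_2|^2\preceq\|u\|_\infty^2\big(\sqrt X\|b_2\|_2^2+\|b_2\|_1^2\big)\preceq X\|u\|_\infty^2.
\]
Finally $|\widehat b_0|^2\leqslant2|\widehat b_0||\widehat b_1|+|\widehat b_2|^2$, and by \eqref{eq:sup},
\[
\int|\theta|^2|\widehat b_0||\widehat b_1|\leqslant\|\widehat b_0\|_\infty\|\theta\|_4^2\|b_1\|_2\preceq\sqrt C\cdot\sqrt X\|u\|_\infty^2\cdot\sqrt{X/C}=X\|u\|_\infty^2.\qedhere
\]
\end{proof}

\subsection{Separation of variables}

\begin{prop}\label{prop:mean}
Fix $\tau$ and $n_0$. Let $n$ run over any set of elements of $\fo$, each written in the form \eqref{eq:n}. Then
\[
\sum_n\Big|\sum_\fr a(\fr)E_n(\fr)\Big|^2\preceq H^2X.
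\]
\end{prop}

\begin{proof}
There are $O(X)$ values of $n$, so terms that are $\preceq H$ for each $n$ can be discarded. Multiplying the decompositions of Lemma \ref{lem:local}, write $w=\sum_\eta w_\eta$ with $\eta=(\eta_v)_{v\in S}$, and put $|\eta|=\prod_v\eta_v$. We have $\|w_\eta\|_\infty\ll H|\eta|^{1/3}$ and $b(\Delta)\ll\sqrt C$, so the scales $|\eta|<L^{-10}$ can be discarded. The number of other scales is $\preceq1$. We may therefore replace $w$ by a single $w_\eta$ in the definition of $E_n(\fr)$.

Suppose first that $|\eta|\sqrt X>CL^\eps$. Apply Poisson summation to $t$ modulo $\fr$. The zero frequency cancels the second term of $E_n(\fr)$. Any other frequency $\xi\in\fr^{-1}$ has $|\eta||s\xi|\gg L^\eps$, while $\widehat w_\eta(y)\ll_NH\prod_v(1+\eta_v|y|_v)^{-N}$ for every $N$. Summing over dyadic boxes with (L1), we find that these frequencies contribute $O(H)$.

Now suppose $|\eta|\sqrt X\leqslant CL^\eps$. The second term of $E_n(\fr)$ vanishes unless $|\eta|=1$. In that case it contributes $\preceq H\sqrt X/C\preceq H$ by \eqref{eq:gbar}. It remains to bound $\sum_n|h_n(s/s_X)|^2$, where
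\[
h_n(x)=\sum_tw_\eta\Big(\frac t{s_Xx}\Big)b(t^2-4n).
\]
Cover $\Omega$ by $O(|\eta|^{-1})$ boxes $\mathcal B$ with radii $c\eta_v$, where $c$ is small and fixed. On each of them $h_n$ is independent of the finite coordinates. The fundamental theorem of calculus in the real coordinates gives
\[
\sup_{\mathcal B}|h_n|^2\ll\sum_E\frac1{\vol\mathcal B}\int_{\mathcal B}\Big|\prod_{v\in E}(\eta_v\partial_v)\,h_n(x)\Big|^2dx,
\]
where $E$ runs over the sets of real places. For fixed $E$ and $x$, the derivative has the form $\sum_tu_tb(t^2-4n)$ with $u$ independent of $n$. By \eqref{eq:cells} and (L1),
\[
\|u\|_\infty^2\preceq H^2|\eta|,\qquad\|u\|_2^2\preceq H^2|\eta|(1+|\eta|\sqrt X)\preceq H^2|\eta|C.
\]
The $n$ with $s/s_X\in\mathcal B$ lie in a box of volume $V\ll|\eta|X\preceq C\sqrt X$. In both of its cases, Lemma \ref{lem:conv} shows that these $n$ contribute $\preceq H^2|\eta|X$. Summing over $\mathcal B$ completes the proof.
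\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

It suffices to treat $X\leqslant N\p<2X$. Fix $\tau$, put $A=Q/c(\tau)$, and sum Proposition \ref{prop:trace} over $N\q\leqslant A$ with coefficients $\beta(\tau,\q)$. The identity term vanishes. By \eqref{eq:pq}, the condition $\p\nmid\q$ can be dropped on the geometric side at a cost $O(HA(XQ)^\eps)$. We are left with $\sum_\fr a^*(\fr)E_n(\fr)$, where
\[
a^*(\fr)=\sum_{N\q\leqslant A}\beta(\tau,\q)a_\q(\fr)\ll A^\eps\sum_{N\q\leqslant A}\frac{N(\q,\fr)}{N\fr}\ll(AN\fr)^\eps\frac A{N\fr}.
\]
By \eqref{eq:tail} and \eqref{eq:gbar} we may truncate at $N\fr\leqslant(2XQ)^{O(1)}$. Apply Proposition \ref{prop:mean} to each dyadic range of $N\fr$ and each $n_0$. The contribution of the type $\tau$ then has $\ell^2$-norm in $\p$ at most $O(HA\sqrt X(XQ)^\eps)$. We conclude by Minkowski's inequality and \eqref{eq:types}.\qed

\section{Low orders contributions}\label{sec:low}

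Theorem \ref{thm:A} is the case $\beta=1$ of the next statement.

\begin{prop}\label{prop:weighted}
If $\widehat\phi$ is supported in $[-\vartheta,\vartheta]$ with $\vartheta<2$, then uniformly in admissible $\beta$,
\[
\sum_{\pi\in\cA(Q)}\beta(\pi)D(\pi,\phi)=\Big(\widehat\phi(0)+\frac{\phi(0)}2\Big)\sum_{\pi\in\cA(Q)}\beta(\pi)+O\Big(\frac{Q^2}{\log Q}\Big).
\]
\end{prop}

\begin{proof}
By \eqref{eq:count} and \eqref{eq:types}, the sum of $1+\sum_{\p\mid\q}(\log N\p)/N\p$ over $\cA(Q)$ is $O(Q^2)$. Treating $\cA(\sqrt Q)$ separately, we see that the error terms of Lemma \ref{lem:explicit} total $O(Q^2/\log Q)$.

For the second order terms, Proposition \ref{prop:trace} and Corollary \ref{coro:trivial} give
\[
\sum_{c(\tau)N\q\leqslant Q}\Big|\sum_{\pi\in\cA(\tau,\q)}\lambda_\pi(\p^2)\Big|\ll\frac{Q^2}{N\p}+Q^{1+\eps}N\p\qquad(N\p\leqslant Q^{\vartheta/2}).
\]
We again treat $\cA(\sqrt Q)$ separately, where $P^{(2)}\ll1$. So $P^{(2)}$ contributes $O(Q^2/\log Q+Q^{1+\vartheta/2+\eps})$.

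For the first order terms we separate $\p$ from $c(\pi)$ by
\begin{equation}\label{eq:sep}
\frac1{\log c(\pi)}\widehat\phi\Big(\frac{\log N\p}{\log c(\pi)}\Big)=\frac1{2\pi}\int_\R\phi\Big(\frac{y\log c(\pi)}{2\pi}\Big)N\p^{-iy}\,dy.
\end{equation}
The function $\beta(\pi)\phi(y\log c(\pi)/2\pi)$ is an admissible function times a scalar $O((1+|y|)^{-2})$. By Cauchy--Schwarz and Theorem \ref{thm:C}, the primes with $N\p\leqslant X$ contribute
\begin{equation}\label{eq:P1}
O\big(Q\sqrt X(XQ)^\eps\big)
\end{equation}
to $\sum\beta(\pi)P^{(1)}(\pi,\phi)$, even after inserting bounded coefficients depending on $\p$. Take $X=Q^\vartheta$.
\end{proof}

\section{Doubling the support}\label{sec:grh}

Assume GRH. We identify representations with their Jacquet--Langlands transfers to $G'=\PGL_2$. Ideals are now ideals of $\cO_F$ prime to $R$, and $\ff_\pi$ is the conductor of $\pi$ outside $R$. For $V\in C_c^\infty(0,\infty)$ and $P\geqslant2$, put
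\[
\Lambda(\pi)=\sum_\p V\Big(\frac{N\p}P\Big)\frac{\log N\p}{N\p^{1/2}}\lambda_\pi(\p).
\]

\begin{prop}\label{prop:grh}
Let $\vartheta<4$. There is $\delta>0$ such that, for every irreducible representation $\sigma$ of $G_R$, all $\Psi,V\in C_c^\infty(0,\infty)$ and all $Q^{3/2}\leqslant P\leqslant Q^\vartheta$,
\[
\Sigma:=\sum_{\pi\in\cA(G),\ \pi_R\simeq\sigma}\Psi\Big(\frac{N\ff_\pi}Q\Big)\Lambda(\pi)\ll Q^{2-\delta}.
\]
The constant depends on $\vartheta$, $\sigma$ and the supports of $\Psi$ and $V$, and polynomially on bounds for finitely many of their derivatives.
\end{prop}

\subsection{Deduction of Theorem \ref{thm:B}}

Choose an even Schwartz function $\phi_0\geqslant\mathbf 1_{[-1,1]}$ with $\widehat\phi_0$ supported in $(-1,1)$. Put $\phi_1(x)=\sum_{j\in\mathbf Z}\phi_0(x-j)\max_{|y-j|\leqslant1}|\phi(y)|$. Then $\phi_1\geqslant|\phi|$, so $|D(\pi,\phi)|\leqslant D(\pi,\phi_1)$ by GRH. Proposition \ref{prop:weighted} applies to $\phi_1$.

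Given $\epsilon>0$, the counting law, \eqref{eq:count} and \eqref{eq:types} provide a constant $C_0$ and a function $\Psi\in C_c^\infty(0,1)$ with $0\leqslant\Psi\leqslant1$, such that
\[
\beta(\pi)=\mathbf 1_{c(\pi_R)\leqslant C_0}\Psi(c(\pi)/Q)
\]
satisfies $\sum_{\cA(Q)}(1-\beta)\leqslant\epsilon Q^2$ for large $Q$. Both $\beta$ and $1-\beta$ are admissible. Hence $\sum_{\cA(Q)}(1-\beta)|D(\pi,\phi)|\ll\epsilon Q^2$ for large $Q$.

Under GRH for $L(s,\Ad\pi)$ we have $P^{(2)}(\pi,\phi)\ll\log\log 3c(\pi)/\log c(\pi)$, as in \cite[Section 4]{ILS}. So it remains to show that $\sum\beta(\pi)P^{(1)}(\pi,\phi)=o(Q^2)$. Insert a smooth dyadic partition $N\p\asymp P$. For $P<Q^{3/2}$ use \eqref{eq:P1}. For the other $P$, use \eqref{eq:sep} and Proposition \ref{prop:grh} for each of the finitely many $\sigma$ with $c(\sigma)\leqslant C_0$. The factor $N\p^{-iy}$ is absorbed in $V$ at a cost polynomial in $y$. The factor $\phi(y\log c(\pi)/2\pi)$ is absorbed in $\Psi$ and gives rapid decay in $y$. This proves Theorem \ref{thm:B}.\qed

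\medskip
The rest of the section proves Proposition \ref{prop:grh}. We use parameters $2\leqslant M\leqslant Z$ with $Z^{|R|+1}\leqslant Q^{1/2}$. All levels below have norm $Q^{O(1)}$. The exponents in $M^{O(1)}$ and $Z^{O(1)}$ depend only on $F$ and $B$.

\subsection{The relative trace formula}

Write $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$. For an ideal $\m$, let $y_\m$ be an idele, equal to $1$ at $R$, such that $x\mapsto\psi_v(y_\m x)$ has conductor $\m^{-1}\cO_v$ for every $v\notin R$. Thus $|y_\m|_\A\asymp N\m^{-1}$. Fix $\m$ with $N\m\leqslant M$. For $f\in C_c^\infty(G'(\A))$, with kernel $K_f(g,g')=\sum_{\gamma\in G'(F)}f(g^{-1}\gamma g')$, put
\[
I(f)=\iint_{(\A/F)^2}K_f\big(n(x)a(y_\m),n(x')a(y_\m)\big)\psi(x'-x)\,dx\,dx'.
\]
For $f_R\in C_c^\infty(G'_R)$, the spectral expansion of the kernel gives
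\[
I(f_R\otimes\mathbf 1_{K_0(\q)})=\int I_\pi(f_R,\q)\,d\pi.
\]
The integral runs over the cuspidal and Eisenstein spectrum, since characters have no nontrivial Fourier coefficients. Explicitly,
\[
I_\pi(f_R,\q)=\vol K_0(\q)\sum_\varphi W_{\pi(f_R)\varphi}(a(y_\m))\overline{W_\varphi(a(y_\m))},
\]
where $\varphi$ runs over an orthonormal basis of $\pi^{K_0(\q)}$ and $W_\varphi$ is the Whittaker function.

Let $T$ be the element of the spherical Hecke algebra outside $R$ with eigenvalues $\Lambda(\pi)$. A point $g$ of its support is represented by an integral matrix whose determinant generates a prime $\p$, with $N\p\asymp P$. Let $\fc(g)$ be the ideal generated by the lower left entry, and put $T_\q(g)=T(g)\mathbf 1_{\q\mid\fc(g)}$. If no such $\p$ divides $\q$, then
\begin{equation}\label{eq:spec}
I(f_R\otimes T_\q)=\int\Lambda(\pi)I_\pi(f_R,\q)\,d\pi.
\end{equation}

Let $\pi_z$, for $z\in i\R$, be the representation induced from $|\cdot|^z$. With $\widetilde V$ the Mellin transform, put
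\[
\Lambda^\sharp(\pi_z)=\widetilde V(\tfrac12+z)P^{1/2+z}+\widetilde V(\tfrac12-z)P^{1/2-z},
\]
and $\Lambda^\sharp=0$ on the rest of the spectrum. Then $\Lambda^\flat=\Lambda-\Lambda^\sharp$ satisfies
\begin{equation}\label{eq:flat}
\Lambda^\flat(\pi)\ll P^\eps\log2c(\pi).
\end{equation}
This is the usual consequence of the explicit formula under GRH. For cuspidal $\pi$, the squares of primes are controlled by $L(s,\Ad\pi)$, and the higher powers by the exponent $7/64$ towards the Ramanujan conjecture \cite{BB}.

We shall bound the spectral side by Cauchy--Schwarz, in the spirit of \cite{GM}. Let $\mathcal D$ be the finite set of differential operators of the following form. At each real place and on each side, they apply at most once each of the derivations along the upper unipotent, diagonal and lower unipotent subgroups, in this order.

\begin{lemma}\label{lem:soft}
Let $f_R$ be bi-invariant under an open subgroup $U$ of $\prod_{v\in R,\,v\nmid\infty}\PGL_2(\cO_v)$. For any measurable function $m$ on the spectrum,
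\[
\int|m(\pi)I_\pi(f_R,\q)|\,d\pi\ll\frac{M^{O(1)}}{\vol U}\sum_{\partial\in\mathcal D}\sup_\pi|m(\pi)|\,\|\pi_R(\partial f_R)\|.
\]
The supremum is over the cuspidal and Eisenstein $\pi$ having a nonzero $UK_0(\q)$-fixed vector.
\end{lemma}

\begin{proof}
On $\R$ the Dirac mass equals $\kappa_0+\kappa_1'$, with $\kappa_0,\kappa_1$ bounded and compactly supported: take for $\kappa_1$ a smooth truncation of the Heaviside function. Apply this successively along the three subgroups, on both sides. Their product is open in $G'(\R)$, so
\[
f_R\otimes\mathbf 1_{K_0(\q)}=\vol K_0(\q)\sum_{\partial\in\mathcal D}\kappa_\partial*\partial f_R*\kappa_\partial'.
\]
Here each $\kappa_\partial$ and $\kappa'_\partial$ is a fixed bounded function of compact support at infinity, times the idempotent of $UK_0(\q)$.

It follows that $I_\pi(f_R,\q)=\vol K_0(\q)\sum_\partial\langle\pi_R(\partial f_R)\mathcal P'_{\partial,\pi},\mathcal P_{\partial,\pi}\rangle$. The two vectors are the $\pi$-components of functions on $G'(F)\backslash G'(\A)$. Each of these is an average over $x\in\A/F$, with coefficients of modulus one, of the kernel of $\kappa_\partial$ or $\kappa'_\partial$ with one variable fixed at $g=n(x)a(y_\m)$. Only $M^{O(1)}$ elements $\gamma\in G'(F)$ have $g^{-1}\gamma g$ in a fixed compact set. So these functions have squared $L^2$-norm $\ll M^{O(1)}/\vol(UK_0(\q))$. Conclude by Cauchy--Schwarz and Bessel's inequality.
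\end{proof}

\subsection{Selecting the ramified part}

For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G'_v$, put $h_v(g)=|c|_v/|\det g|_v^{1/2}$. Let $\|g\|$ be the Euclidean norm (at real places) or maximum norm (at finite places) of the entries, divided by $|\det g|_v^{1/2}$.

Fix a factorizable $K$-finite unit vector $\varphi_\sigma\in\sigma$ whose Whittaker function is nonzero at $1$. Let $f_\sigma(g)=d_\sigma\overline{\langle\sigma(g)\varphi_\sigma,\varphi_\sigma\rangle}$, where $d_\sigma$ is the formal degree. With $\chi$ smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, define
\[
f_Z=f_\sigma\prod_{v\in R}\chi(\|g_v\|/Z),\qquad f_{Z,s}=f_Z\prod_{v\in R}h_v^s\,\big(1-\chi(Q^3h_v)\big).
\]
For $\pi_R\simeq\sigma$, put $\omega_\pi(\q,\m)=\sum_\varphi|W_\varphi(a(y_\m))|^2$, summed over an orthonormal basis of $\varphi_\sigma\otimes(\pi^R)^{K_0(\q)}$. In what follows, constants may depend polynomially on $|s|$.

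\begin{lemma}\label{lem:test}
\emph{(a)} We have $\vol K_0(\q)\sum_{\pi_R\simeq\sigma}\omega_\pi(\q,\m)\ll M^{O(1)}$, and
\[
\int\Lambda^\flat(\pi)I_\pi(f_Z,\q)\,d\pi=\vol K_0(\q)\sum_{\pi_R\simeq\sigma}\omega_\pi(\q,\m)\Lambda(\pi)+O\big(M^{O(1)}Z^{-1/2}Q^\eps\big).
\]
\emph{(b)} If $\re s=1+\eps$, then $\int\Lambda^\flat(\pi)I_\pi(f_{Z,s},\q)\,d\pi\ll Z^{O(1)}Q^\eps$.

\noindent\emph{(c)} If $f_R=f_Z$, or $f_R=f_{Z,s}$ with $\re s=0$, then
\[
\int\Lambda^\sharp(\pi)I_\pi(f_R,\q)\,d\pi\ll Z^{O(1)}Q^\eps P^{1/4}/N\q.
\]
\end{lemma}

\begin{proof}
(a) The $K$-finite matrix coefficients of a discrete series of $G'_v$ are $O(\|g\|^{-2})$. Those of a local component $\pi_v$ in the spectrum are $O(\|g\|^{-3/4})$, uniformly for unit vectors of given $K$-types \cite{BB}, \cite[Section 2.5]{MV}. The set $\|g\|\leqslant Z$ has volume $O(Z^2)$. The derivatives of $f_Z$ of bounded order have $K$-types in a fixed finite set. Applying the Casimir operators as well, we get for all $Z\geqslant2$
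\[
\|\pi_R(\partial f_Z)\|\ll1,\qquad\|\pi_R(\partial(f_{2Z}-f_Z))\|\ll Z^{-1/2}/c(\pi_\infty).
\]
The limit of $\pi_R(f_Z)$ as $Z\to\infty$ is given by an absolutely convergent integral of a product of matrix coefficients. By Schur orthogonality, it is the projection onto $\varphi_\sigma$ if $\pi_R\simeq\sigma$, and zero otherwise. The first claim follows from Lemma \ref{lem:soft} with $m=1$ and Fatou's lemma. For the second, apply Lemma \ref{lem:soft} and \eqref{eq:flat} to $f_{2^{j+1}Z}-f_{2^jZ}$, and sum over $j\geqslant0$.

(b) At every $v\in R$,
\begin{equation}\label{eq:slab}
\vol\{g:\|g\|\leqslant Z,\ h_v(g)\leqslant y\}\ll Z^{O(1)}y.
\end{equation}
At a real place, $h_v$ is invariant under upper unipotent translations and is an eigenfunction of diagonal ones, on both sides. An operator $\partial\in\mathcal D$ involves at most two lower unipotent derivations there, and they are applied last. So the local factor of $\partial f_{Z,s}$ is $O(Z^{O(1)}h_v^{\re s-2})$, which is integrable by \eqref{eq:slab}.

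At the finite places of $R$, split $f_{Z,s}$ according to the values $y_v$ of $h_v$. Such a piece is bi-invariant under the matrices congruent to $1$ modulo an ideal of norm $Z^{O(1)}$ whose lower left entry has size at most $Z^{-O(1)}\min(1,y_v)$. They form a group $U$ with $\vol U\gg Z^{-O(1)}\prod y_v$. The image of the piece under $\partial$ has $L^1$-norm $\ll Z^{O(1)}\prod y_v^{1+\eps}$, and this bounds its operator norm.

By the Casimir operators, that operator norm is also $\ll Q^{O(1)}/c(\pi_\infty)$. The finite conductor of $\pi$ is $Q^{O(1)}$. So the factor $\log2c(\pi)$ in \eqref{eq:flat} costs only $O(\log Q)$. Apply Lemma \ref{lem:soft} and sum over the $y_v\leqslant Z$.

(c) Up to a factor $O(1)$ independent of $z$, $I_{\pi_z}(f_R,\q)$ is an Euler product of the local distributions
\[
J_{z,v}=\sum_\varphi\ell(\pi_z(f_v)\varphi)\overline{\ell(\varphi)},\qquad\ell(\varphi)=\int_{F_v}\varphi(x)\overline{\psi_v(y_\m x)}\,dx.
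\]
Here we use the model of $\pi_{z,v}$ on functions of $x\in F_v$, with action
\[
\pi_z(g)\varphi(x)=|\det g|^{1/2+z}|a+cx|^{-1-2z}\varphi\Big(\frac{b+dx}{a+cx}\Big).
\]
We continue each factor holomorphically to $|\re z|\leqslant1/4$.

If $v\notin R$ and $v\nmid\q\m$, then $J_{z,v}=\zeta_v(1+2z)^{-1}\zeta_v(1-2z)^{-1}$, up to a constant at the different.

Let $v\mid\q\m$ and $e=v(\q)$. An orthogonal basis of the $K_0(\p_v^e)$-fixed vectors is given by the restrictions of $\max(1,|x|)^{-1-2z}$ to the sets where $\min(q_v^e,\max(1,|x|))=q_v^i$, for $0\leqslant i\leqslant e$. Their squared norms are $\asymp q_v^{-i}$. The shells $|x|>q_v^{v(\m)+1}$ contribute nothing to $\ell$. When $v\nmid\m$, only $i=0,1$ survive, and the products $\ell(\varphi)\overline{\ell(\varphi)}$ are fixed multiples of $1$ and $q_v^{-2}$. In all cases
\[
J_{z,v}\ll q_v^{O(v(\m))}\vol K_0(\p_v^e).
\]

Let $v\in R$. For $f_Z$, the sum defining $J_{z,v}$ involves only a fixed finite set of $K$-types. Their Jacquet integrals are entire and of polynomial growth in vertical strips. Hence $J_{z,v}\ll(Z(1+|z|))^{O(1)}$. The function $f_{Z,s}$ is supported in $c\neq0$. There $J_{z,v}$ is integration against a Bessel function (see \cite{BM}). The substitution $y=a+cx$ in the model above shows that this function is a constant multiple of
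\[
\psi_v\Big(\frac{a+d}c\Big)\frac{|\det g|^{1/2+z}}{|c|}\int_{F_v^\times}|y|^{-2z}\psi_v\Big(-\frac{y+y^{-1}\det g}c\Big)\frac{dy}{|y|}.
\]
Normalize $|\det g|\asymp1$, so that $|c|\ll Z$. Estimate the range $Z^{-2}\ll|y|\ll Z^2$ trivially. Outside it, use nonstationary phase, which gives zero at finite places. The Bessel function is thus $\ll(Z(1+|z|))^{O(1)}h_v^{-1}$. By \eqref{eq:slab}, $J_{z,v}\ll(Z(1+|z|))^{O(1)}\log Q$.

Altogether, $\zeta_F(1+2z)\zeta_F(1-2z)I_{\pi_z}(f_R,\q)$ is holomorphic in $|\re z|\leqslant1/4$, and is $\ll(Z(1+|z|))^{O(1)}Q^\eps/N\q$ there. Move the two terms of $\Lambda^\sharp$ to the lines $\re z=\mp(1/4-\eps)$. By GRH no pole is crossed, and $1/\zeta_F(1\pm2z)$ grows at most polynomially. The rapid decay of $\widetilde V$ gives the claim.
\end{proof}

\subsection{Removing the harmonic weights}

We follow the principle of \cite{ILS}, in a form that includes the oldforms. Put $m(\pi,\q)=\dim(\pi^R)^{K_0(\q)}$, which is the number of divisors of $\q/\ff_\pi$. Fix $\Psi_0\in C_c^\infty(1/2,1)$ of integral one.

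\begin{lemma}\label{lem:weights}
There is $c_\sigma>0$ such that, for $\pi_R\simeq\sigma$ and $\ff_\pi\mid\q$,
\[
\sum_\m\Psi_0\Big(\frac{N\m}M\Big)\frac{N\m}M\,\omega_\pi(\q,\m)=c_\sigma m(\pi,\q)+O\Big(Q^\eps\Big(\frac{N\q}{MN\ff_\pi}\Big)^{1/4}\Big).
\]
\end{lemma}

\begin{proof}
Take a basis of factorizable unit vectors $\varphi$. By the Rankin--Selberg formula \cite[Section 2.2]{MV}, the residue at $s=1$ of $\int_{\A^\times}|W_\varphi(a(y))|^2|y|^{s-1}d^\times y$ is a constant depending only on $F$. Hence
\[
\sum_\m|W_\varphi(a(y_\m))|^2N\m^{1-s}=c_\sigma\frac{\mathcal L(s)}{\operatorname{Res}_{s=1}\mathcal L}\prod_{v\mid\q}\frac{\mathcal L_v(s)}{\mathcal L_v(1)}.
\]
Here $\mathcal L(s)$ is $\zeta_F(s)L(s,\Ad\pi)/\zeta_F(2s)$ without its factors at $R$ and $\q$. The local series is $\mathcal L_v(s)=\sum_{i\geqslant0}|W_i|^2q_v^{i(1-s)}$, where $W_i$ is the local Whittaker value for $v(\m)=i$.

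By newform theory, $\sum_iW_ix^i$ is a polynomial of degree at most $r=v(\q/\ff_\pi)$, divided by $(1-\alpha_1q_v^{-1/2}x)(1-\alpha_2q_v^{-1/2}x)$ with $|\alpha_1|,|\alpha_2|\leqslant1$. This denominator is $\asymp1$ for $|x|\leqslant q_v^{1/8}$. Parseval's identity on the circles $|x|=1$ and $|x|=q_v^{1/8}$ gives $\mathcal L_v(s)/\mathcal L_v(1)\ll q_v^{r/4}$ for $\re s\geqslant3/4$.

Under GRH, $\mathcal L(s)/\operatorname{Res}_{s=1}\mathcal L\ll(Q|s|)^\eps$ on $\re s=3/4$. Apply Mellin inversion, shift the contour to that line, and sum over $\varphi$.
\end{proof}

\subsection{The complementary level}

The next lemma is an adelic form of the level switching of \cite{BCL}.

\begin{lemma}\label{lem:switch}
Let $\Psi_1\in C_c^\infty(0,\infty)$, $N\fl\leqslant Z$ and $Q/M\leqslant Y\leqslant Q$. Then
\[
\sum_{\q:\ \fl\mid\q}\Psi_1\Big(\frac{N\q}Y\Big)I(f_Z\otimes T_\q)\ll Z^{O(1)}Q^\eps\Big(\frac{\sqrt P}Q+P^{1/4}\Big).
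\]
\end{lemma}

\begin{proof}
Open the kernels. For upper triangular $\gamma$, integration over $x$ and $x'$ leaves only the unipotent elements, on which $T$ vanishes. The same holds with $f_{Z,s}$ in place of $f_Z$.

For any other $\gamma$, let $g=a(y_\m)^{-1}n(-x)\gamma n(x')a(y_\m)$ lie in the support of $f_Z\otimes T$, with associated prime $\p$ and ideal $\fc=\fc(g)$. The product formula gives $\prod_vh_v(g)=|y_\m|_\A$, that is,
\begin{equation}\label{eq:product}
N\fc=N\p^{1/2}|y_\m|_\A^{-1}\prod_{v\in R}h_v(g).
\end{equation}
Since $h_v\leqslant Z$, we get $N\fc\ll P^{1/2}Z^{|R|+1}\leqslant P^{5/6}$. Since $N\fc\geqslant1$, we also get $h_v(g)\geqslant Q^{-3}$ for $v\in R$ and large $Q$. So the cutoffs $1-\chi(Q^3h_v)$ equal $1$ at $g$.

The map $\q\mapsto\fr=\fc\fl/\q$ permutes the multiples of $\fl$ that divide $\fc$. Therefore
\[
\sum_{\fl\mid\q\mid\fc}\Psi_1\Big(\frac{N\q}Y\Big)=\sum_{\fl\mid\fr\mid\fc}\Psi_1\Big(\frac{N\fc\,N\fl}{Y N\fr}\Big).
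\]
By Mellin inversion and \eqref{eq:product}, the sum in the lemma equals
\[
\frac1{2\pi i}\int_{(0)}\widetilde\Psi_1(-s)\Big(\frac{\sqrt P\,N\fl}{|y_\m|_\A Y}\Big)^s\sum_{\substack{\fl\mid\fr\\N\fr\ll P^{5/6}}}\frac{I(f_{Z,s}\otimes T^s_\fr)}{N\fr^s}\,ds,
\]
where $T^s$ is defined like $T$, with $V(x)x^{s/2}$ in place of $V(x)$.

No prime of norm $\asymp P$ divides $\fr$, so \eqref{eq:spec} applies. The parts coming from $\Lambda^\sharp$ and $\Lambda^\flat$ are entire in $s$, with polynomial growth in vertical strips. Keep the first on $\re s=0$, where Lemma \ref{lem:test}(c) bounds it by $Z^{O(1)}Q^\eps P^{1/4}$. Move the second to $\re s=1+\eps$, where Lemma \ref{lem:test}(b) bounds it by $Z^{O(1)}Q^\eps\sqrt P/Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:grh}]
By M\"obius inversion,
\[
\Sigma=\sum_\fd\lambda_2(\fd)\sum_\q\Psi\Big(\frac{N\fd\,N\q}Q\Big)\sum_{\pi_R\simeq\sigma}m(\pi,\q)\Lambda(\pi).
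\]
We have $\Lambda(\pi)\ll Q^\eps$ by \eqref{eq:flat}. By \eqref{eq:count}, $O(N\ff)$ of these $\pi$ have $\ff_\pi=\ff$. So the terms with $N\fd>M$ contribute $O(Q^{2+\eps}/M)$. In the other terms, replace $m(\pi,\q)$ using Lemma \ref{lem:weights}, at a total cost $O(Q^{2+\eps}M^{-1/4})$.

Next insert
\[
1=\vol K_0(\q)\cdot N\q\sum_{\fl\mid\q}\frac{\mu^2(\fl)}{N\fl}.
\]
By the first claim of Lemma \ref{lem:test}(a), the terms with $N\fl>Z$ contribute $O(M^{O(1)}Q^{2+\eps}/Z)$. By \eqref{eq:spec} and parts (a) and (c) of that lemma,
\[
\vol K_0(\q)\sum_{\pi_R\simeq\sigma}\omega_\pi(\q,\m)\Lambda(\pi)=I(f_Z\otimes T_\q)+O\Big(\frac{M^{O(1)}Q^\eps}{Z^{1/2}}+\frac{Z^{O(1)}Q^\eps P^{1/4}}{N\q}\Big).
\]
Apply Lemma \ref{lem:switch} with $Y=Q/N\fd$ and $\Psi_1(x)=x\Psi(x)$, and sum trivially over $\fd$, $\m$ and $\fl$. This gives
\[
\Sigma\ll Q^{2+\eps}\big(M^{-1/4}+M^{O(1)}Z^{-1/2}\big)+Z^{O(1)}Q^\eps\big(\sqrt P+QP^{1/4}\big).
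\]
Since $P\leqslant Q^\vartheta$ with $\vartheta<4$, we obtain a power saving by taking $Z$ to be a small power of $Q$, and then $M$ a small power of $Z$.
\end{proof}

\section{Non-vanishing of $L$-functions}\label{sec:nv}

We prove Corollary \ref{coro} by the argument of \cite{ILS}. Let $\widehat\phi_0\geqslant0$ be even, smooth, supported in $(-2,2)$, of integral one, and close in $L^2$ to $\frac14\mathbf 1_{[-2,2]}$. Then $\phi=\phi_0^2$ is nonnegative and $\phi(0)=1$. Its Fourier transform is supported in $(-4,4)$, and $\widehat\phi(0)=\|\widehat\phi_0\|_2^2$ is as close to $1/4$ as we wish.

Under GRH the order of vanishing at $1/2$ is at most $D(\pi,\phi)$. Theorem \ref{thm:B} therefore gives
\[
\limsup_{Q\to\infty}\sum_{m\geqslant1}mp_m(Q)\leqslant\frac14+\frac12.
\]
The second claim follows from $p_0(Q)\geqslant1-\sum_{m\geqslant1}mp_m(Q)$.\qed

\end{document}
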